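\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\lin}{\lambda_{\mathrm{in}}}
\newcommand{\lout}{\lambda_{\mathrm{out}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Optimal regularity in a parabolic free transmission problem]{A parabolic free transmission problem: optimal regularity and extremal singularities}
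\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal regularity of solutions to $\partial_t c(u)=\Delta u$, where the slope of $c$ jumps from $a_-$ to $a_+$ at the origin, in every dimension and for every ratio $a_+/a_-$. The sharp exponent is the homogeneity $\alpha\in(0,2)$ of a radial self-similar solution. In particular, we find exactly when solutions are Lipschitz, and we obtain the optimal regularity for the associated parabolic Bellman equation. The proof rests on a monotonicity formula for $|\Delta u|$. We then show that the radial solution is the only singularity of order $\alpha$, and that it is isolated and stable. At every other singular point, the solution vanishes to order at least $\alpha+\eta$, for a universal $\eta>0$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the two-phase problem
\begin{equation}\label{FBP}
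\begin{cases}
a_+u_t-\Delta u=0 & \hbox{in}~\{u>0\},\\
a_-u_t-\Delta u=0 & \hbox{in}~\{u<0\},\\
|\nabla u^+|=|\nabla u^-| & \hbox{on}~F(u):=\{u=0\},
\end{cases}
\end{equation}
where $a_\pm$ are distinct positive constants. Changing the sign of $u$ if necessary, we assume that $\kappa:=a_+/a_->1$. By a \textit{solution} we mean a continuous function which satisfies, in the sense of distributions,
\begin{align}
&\partial_t c(u)=\Delta u,\label{eq}\\
&c(s)=a_+s^+-a_-s^-.\label{cu}
\end{align}

This equation describes heat flow in a material whose conductivity jumps at a critical temperature \cite{KSC}. It is also the equation for $u=w_t$ when $w$ solves $c(w_t)=\Delta w$, that is,
\begin{equation}\label{bellman}
w_t=\min\Big(\frac{\Delta w}{a_+},\frac{\Delta w}{a_-}\Big).
\end{equation}
This is the simplest parabolic Bellman equation, and it is also known as Barenblatt's equation of elasto-plastic filtration; see \cite{KPV,PQR} and their references.

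Solutions of \eqref{eq} are H\"older continuous by the De Giorgi--Nash theorem, and those of \eqref{bellman} are $C^{2,\sigma}$ by the work of Evans and Lenhart \cite{EL}. In both cases the exponent is unspecified. Caffarelli and Stefanelli \cite{CS} showed, for $\kappa=2$, that $u$ need not be Lipschitz in time. Kriventsov and Soria-Carro \cite{KSC} proved that flat free boundaries are smooth. They also raised the question of Lipschitz regularity in space, pointed to the lack of a monotonicity formula as an obstacle, and gave a counterexample for $n\ge3$ and $\kappa$ large. We are not aware of a sharp regularity result for any $n$ and $\kappa$.

For the elliptic analogues, Lipschitz regularity holds for scalar coefficients \cite{KLS} and for matrix coefficients in the plane \cite{CDSS}. Fern\'andez-Real \cite{FR} recently showed that it fails in dimension four. We refer to his paper for the state of the optimal regularity problem for Bellman equations.

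The counterexamples of \cite{CS,KSC} have the form
\begin{equation}\label{U}
U(x,t)=(-t)^{\alpha/2}f\Big(\frac{|x|}{\sqrt{-t}}\Big),\qquad t<0,
\end{equation}
where $f(0)=1$, $f>0$ in $[0,R)$, and $f<0$ in $(R,\infty)$. Thus the positive phase is a ball which shrinks to a point, and $U$ continues as a negative solution for $t>0$. The exponent $\alpha=\alpha(n,\kappa)\in(0,2)$ is determined by
\begin{equation}\label{alpha}
z_M(\alpha)=\kappa\, z_T(\alpha),
\end{equation}
where $z_M(\alpha)$ is the first positive zero of the Kummer function and $z_T(\alpha)$ is the last positive zero of the Tricomi function, both with parameters $(-\alpha/2,n/2)$. As $\kappa$ increases from $1$ to $\infty$, $\alpha$ decreases from $2$ to $0$ if $n\geq2$, and from $2$ to $1$ if $n=1$. We recall the construction in Section~\ref{sec:selfsimilar}.

We show that no solution is less regular than $U$. The main point is to estimate $u_t$ in $L^1$, instead of estimating $u$ or $\nabla u$. By Kato's inequality \cite{K},
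$$
\partial_t|\Delta u|\le\Delta|u_t|,
$$
so $|u_t|$ is a subsolution of an equation $\partial_t(a\rho)=\Delta\rho$ with $a_-\le a\le a_+$. We test this inequality with a kernel $\Phi>0$ which is a supersolution of the dual equation for \textit{every} such $a$, and find that $\int|\Delta u|\Phi\,dx$ is nonincreasing. The kernel is homogeneous of degree $2-n-\alpha$, and this is exactly what is needed to reach the exponent $\alpha$.

Several ingredients come from earlier work. Up to time reversal, $\Phi$ is the anomalous self-similar solution of Barenblatt's equation studied by Kamin, Peletier, and V\'azquez \cite{KPV}; see also \cite{AT,AV}. The Appell transform which relates such solutions to \eqref{U} is due to Caffarelli and Stefanelli \cite[Section~4]{CS}. Duality arguments for $\partial_t(a\rho)=\Delta\rho$ are familiar from reaction-diffusion systems \cite{PS}. What appears to be new is their combination into a monotonicity formula for arbitrary solutions of \eqref{eq}.

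The formula also has a rigid equality case, which identifies $U$. To turn this into a local statement, we prove that $U$ is nondegenerate, and we iterate in the manner of Allard and Almgren \cite{AA}. Nondegeneracy is delicate for the modes that deform the sphere into an ellipsoid, and we treat these with an explicit positive solution of the linearized equation.

\medskip

We now state our results. We write $Q_r=B_r\times(-r^2,0]$, $\QQ_r=B_r\times(-r^2,r^2)$, and $|z|=(|x|^2+|t|)^{1/2}$ for $z=(x,t)$. If $k<\beta\le k+1$ with $k$ an integer, $\CC^\beta$ denotes the parabolic H\"older space $C^{k,\beta-k}$. In particular, $\CC^1$ is the Lipschitz class. Constants that depend only on $n$, $a_+$, and $a_-$ are called \textit{universal}.

\begin{thm}[Optimal regularity]\label{thm1}
Let $c$ be given by \eqref{cu} or, more generally, let $c$ be any Lipschitz function with
\begin{equation}\label{general}
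a_-\le c'\le a_+\quad\hbox{a.e.}
\end{equation}
If $u$ is a bounded solution of \eqref{eq} in $Q_1$, then
$$
\|u\|_{\CC^{\alpha}(Q_{1/2})}\le C\|u\|_{L^\infty(Q_1)},
$$
where $\alpha=\alpha(n,\kappa)$ and $C$ is universal.
\end{thm}

The exponent cannot be improved in time or in space, since $U(0,t)=(-t)^{\alpha/2}$ for $t<0$ and $U(x,0)$ is a negative multiple of $|x|^\alpha$. From now on, $c$ is given by \eqref{cu} unless we refer to \eqref{general}.

\begin{cor}[Lipschitz regularity]\label{cor1}
Let $n\ge2$ and $\kappa_n=z_M(1)/z_T(1)$. All solutions of \eqref{FBP} are locally Lipschitz in space if and only if $\kappa\le\kappa_n$. If $\kappa<\kappa_n$, or if $n=1$, their gradients are H\"older continuous.
\end{cor}

For example, $\kappa_3\approx4.51$. The counterexample in \cite[Section~8]{KSC} covers precisely the range $\kappa>\kappa_n$ for $n\geq3$, so that range is optimal.

We call $z_0\in F(u)$ \textit{regular} if $u$ is $\CC^{3/2}$ near $z_0$ and $\nabla u(z_0)\ne0$, and \textit{singular} otherwise. Near a regular point, $u$ solves \eqref{FBP} classically and its rescalings are close to a plane, so $F(u)$ is smooth in space and time by \cite[Theorem~1.1]{KSC}. This is our only use of that theorem.

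\begin{thm}[Classification]\label{thm2}
There are universal constants $\eta\in(0,1)$ and $C$ with the following property. Let $u$ be a solution in $\QQ_1$ with $|u|\le1$, and let $z_0\in\QQ_{1/2}$ be a singular point. Then there is $\theta\in[0,C]$ such that
$$
|u(z_0+z)-\theta U(z)|\le C|z|^{\alpha+\eta}\quad\hbox{for all}~z\in\QQ_{1/2}.
$$
If $\theta>0$, then $z_0$ is an isolated point of the singular set.
\end{thm}

The singularities with $\theta>0$ cannot be removed by a small perturbation.

\begin{thm}[Stability]\label{thm3}
There are universal constants $\delta_0,\nu,\eta\in(0,1)$ and $C$ with the following property. If $u$ is a solution in $\QQ_1$ and $\|u-U\|_{L^\infty(\QQ_1)}\le\delta\le\delta_0$, then there are $z_*=(x_*,t_*)$ and $\theta$, with $|x_*|+|t_*|+|\theta-1|\le C\delta$, such that
\begin{equation}\label{expansion}
|u(z_*+z)-\theta U(z)|\le C\delta^\nu|z|^{\alpha+\eta}\quad\hbox{for all}~z\in\QQ_{1/4}.
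\end{equation}
The point $z_*$ is the only singular point in $z_*+\QQ_{1/8}$. In this cylinder, the other free boundary points have $t<t_*$, and for $t<t_*$ close to $t_*$ they form a smooth radial graph
$$
|x-x_*|=R\sqrt{t_*-t}\,\big(1+O((t_*-t)^{\eta/2})\big).
$$
\end{thm}

Our last result concerns \eqref{bellman}. Its viscosity solutions are classical \cite{EL,W}.

\begin{thm}[Bellman equation]\label{thm4}
If $w$ is a bounded classical solution of \eqref{bellman} in $\QQ_1$, then
$$
\|w_t\|_{\CC^\alpha(\QQ_{1/2})}+\|w\|_{C^{2,\min(\alpha,1)}(\QQ_{1/2})}\le C\|w\|_{L^\infty(\QQ_1)},
$$
with $C$ universal. Both exponents are optimal.
\end{thm}

We do not estimate the size of the set of singular points with $\theta=0$. That seems to require a unique continuation principle, which we do not have.

Section~\ref{sec:prelim} collects basic estimates, and Section~\ref{sec:selfsimilar} constructs $U$ and $\Phi$. The monotonicity formula is proved in Section~\ref{sec:monotonicity}, and Theorem~\ref{thm1} in Section~\ref{sec:optimal}. Section~\ref{sec:linear} treats the linearization at $U$. Theorems~\ref{thm3}, \ref{thm2}, and \ref{thm4} are proved in Sections~\ref{sec:stability}, \ref{sec:classification}, and \ref{sec:bellman}, respectively.

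\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
For $r>0$ and $z=(x,t)$, we write $rz=(rx,r^2t)$, and homogeneity always refers to this dilation. We set $Q_r(z_0)=z_0+Q_r$ and $\QQ_r(z_0)=z_0+\QQ_r$. Local statements in $Q_1$ are understood up to the top of the cylinder. They transfer to $\QQ_1$ by a covering argument. The letter $C$ denotes a universal constant unless otherwise stated.

\subsection{Function spaces}
The space $W^{2,1}_2$ consists of the functions with $v,\nabla v,D^2v,v_t\in L^2$. Let $\PP_k$ be the polynomials of parabolic degree at most $k$, so that $\PP_1$ consists of the affine functions of $x$. Define
$$
E_k(v,Q)=\inf_{P\in\PP_k}\|v-P\|_{L^\infty(Q)}.
$$
By Campanato's characterization, if $k<\beta\le k+1$, then an interior $\CC^\beta$ estimate for a bounded function $v$ is equivalent to a uniform bound for $r^{-\beta}E_k(v,Q_r(z_0))$.

\begin{lem}\label{lem:campanato}
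Let $k\ge0$ be an integer, $0<\beta<k+1$, and $0\le d<1$. Let $v$ be bounded and continuous in $Q_1$, with $G=v_t-\Delta v\in L^1(Q_1)$. Assume one of the following:
\begin{enumerate}[$(a)$]
\item $|G|\le K\rho^{\beta-2}$ in $Q_\rho$ whenever $d<\rho\le1$;
\item $\int_{Q_\rho(z)\cap Q_1}|G|\le K\rho^{n+\beta}$ for all $z\in Q_1$ and $\rho>0$.
\end{enumerate}
Then, for $d<\rho\le1$ and with $C=C(n,k,\beta)$,
$$
E_k(v,Q_\rho)\le C\big(E_k(v,Q_1)+K\big)\rho^\beta.
$$
If $\beta>k\ge1$, then also $E_{k-1}(v,Q_\rho)\le C(E_{k-1}(v,Q_1)+K)\rho^k$. In case $(a)$, the same holds with $\QQ$ in place of $Q$.
\end{lem}

\begin{proof}
The heat potential $p$ of $G\chi_{Q_\rho}$ satisfies $|p|\le CK\rho^\beta$ in $Q_\rho$. This is clear in case $(a)$. In case $(b)$, it follows by summing over dyadic shells, since the heat kernel is bounded by $C|z|^{-n}$. As $v-p$ is caloric in $Q_\rho$, interior estimates give
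$$
E_k(v,Q_{\lambda\rho})\le C\lambda^{k+1}E_k(v,Q_\rho)+CK\rho^\beta\quad\hbox{for}~0<\lambda<1.
$$
We fix $\lambda$ small and iterate to get the first estimate.

For the second, let $P_j\in\PP_k$ be a best approximation of $v$ in $Q_{2^{-j}}$. The terms of degree $k$ in $P_0$ have coefficients bounded by $CE_{k-1}(v,Q_1)$. Those of $P_j$ and $P_{j+1}$ differ by at most $C(E_k(v,Q_1)+K)2^{-j(\beta-k)}$, which is summable.
\end{proof}

\subsection{Weak solutions}
Let $\cS(Q)$ be the class of functions $v\in W^{2,1}_{2,loc}(Q)$ such that $av_t=\Delta v$ a.e., for some measurable $a:Q\to[a_-,a_+]$.

\begin{lem}\label{lem:S}
There is a universal $\sigma\in(0,1)$ such that, for all $v\in\cS(Q_1)$ and $r<1$,
$$
\|v\|_{\CC^\sigma(Q_r)}+\|v\|_{W^{2,1}_2(Q_r)}\le C(r)\|v\|_{L^2(Q_1)}.
$$
Moreover, $v$ is a uniform limit in $Q_r$ of smooth functions in $\cS(Q_r)$. In particular, $v$ can be compared with classical barriers.
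\end{lem}

\begin{proof}
Suppose first that $v$ is smooth. The $\CC^\sigma$ bound is the Krylov--Safonov estimate combined with the local maximum principle \cite[Chapter~VII]{L}. Let $\zeta$ be a cutoff function, and normalize $v$ so that $|v|\le1$ on its support. Multiplying the equation by $\zeta^4v_t$ and by $\zeta^2v$, we get
$$
\int\zeta^4v_t^2\le C\int\zeta^2|\nabla v|^2\le C+C\int\zeta^2|v_t|.
$$
This bounds $v_t$ and $\Delta v$ in $L^2$, and elliptic estimates on time slices bound $D^2v$.

In general, fix $r<r'<1$ and take smooth $a_j\in[a_-,a_+]$ with $a_j\to a$ a.e. Let $e_j\in W^{2,1}_2(Q_{r'})$ solve $a_j\partial_te_j-\Delta e_j=(a-a_j)v_t$, with zero data on the parabolic boundary. Multiplying by $\partial_te_j$, we obtain $a_-\|\partial_te_j\|_{L^2}\le\|(a-a_j)v_t\|_{L^2}\to0$. The functions $v_j=v+e_j$ solve $a_j\partial_tv_j=\Delta v_j$, so they are smooth, and they converge to $v$ in $L^2$. The result follows from the smooth case.
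\end{proof}

\begin{lem}\label{lem:kato}
Let $u$ be a solution of \eqref{eq}, \eqref{general} in a cylinder $Q$. Then $u\in\cS(Q)$ and, if $a$ denotes the corresponding coefficient,
$$
\mu:=\Delta|u_t|-\partial_t(a|u_t|)
$$
is a nonnegative measure in the interior of $Q$.
\end{lem}

\begin{proof}
For $h>0$, let
$$
d_h=\frac{u(x,t)-u(x,t-h)}{h},\qquad e_h=\frac{c(u(x,t))-c(u(x,t-h))}{h}.
$$
The average $u_h=\frac1h\int_{t-h}^tu\,ds$ satisfies $\partial_tu_h=d_h$ and $\Delta u_h=e_h$. Both functions are continuous, so $u_h\in\cS$ by \eqref{general}. By Lemma~\ref{lem:S}, $u\in W^{2,1}_{2,loc}$. Hence $d_h\to u_t$ and $e_h\to\partial_tc(u)=\Delta u$ in $L^2_{loc}$, and $\Delta u=au_t$ with $a_-\le a\le a_+$.

Next, $\partial_te_h=\Delta d_h\in L^2_{loc}$ and $\sgn e_h=\sgn d_h$. By Kato's inequality,
$$
\partial_t|e_h|=\sgn(d_h)\Delta d_h\le\Delta|d_h|,
$$
and we let $h\to0$.
\end{proof}

Note that $u_t=0$ a.e.\ on $\{u=0\}$. For \eqref{cu}, we may thus take $a=a_+$ on $\{u>0\}$ and $a=a_-$ elsewhere. By Lemmas~\ref{lem:S} and \ref{lem:kato}, locally bounded sequences of solutions have subsequences that converge to solutions, locally uniformly and weakly in $W^{2,1}_{2,loc}$.

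\begin{lem}\label{lem:barrier}
If $v\in\cS(\QQ_L)$ and $L\ge2$, then
$$
\sup_{\QQ_1}|v|\le\sup_{B_L}|v(\cdot,-1)|+Ce^{-L/\sqrt n}\sup_{\QQ_L}|v|.
$$
Consequently, two solutions in $\R^{n+1}$ with polynomial growth that agree for $t\le0$ agree everywhere.
\end{lem}

\begin{proof}
The function $b=e^{(t+1)/a_-}\sum_i\cosh x_i$ satisfies $ab_t\ge\Delta b$ whenever $a\ge a_-$, and $b\ge\frac12e^{|x|/\sqrt n}$ for $t\geq-1$. The estimate follows by comparison in $B_L\times[-1,1]$. For the last statement, we apply it to the rescalings of $\int_0^t(u_1-u_2)\,ds\in\cS(\R^{n+1})$ and let $L\to\infty$.
\end{proof}

\section{Self-similar solutions}\label{sec:selfsimilar}

\subsection{The profile}
The construction follows \cite{CS}; see also \cite[Section~8]{KSC}. Let $\lin(r)$ and $\lout(r)$ be the lowest values of $\lambda$ for which
$$
\Delta\psi-\tfrac12y\cdot\nabla\psi+\tfrac\lambda2\psi=0
$$
has a nontrivial solution in $L^2(e^{-|y|^2/4}dy)$ with zero Dirichlet data, in $B_r$ and in $\Rn\setminus\overline{B_r}$, respectively. Both are continuous in $r$. The function $\lin$ decreases strictly from $\infty$ to $0$. The function $\lout$ increases strictly to $\infty$, starting from $0$ if $n\ge2$, because points have zero capacity, and from $1$ if $n=1$, because of the eigenfunction $|y|$. The eigenfunction $|y|^2-2n$ shows that both equal $2$ at $r=\sqrt{2n}$.

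Hence, there is a unique $R>0$ such that
\begin{equation}\label{defalpha}
\lin(\sqrt{a_+}R)=\lout(\sqrt{a_-}R)=:\alpha.
\end{equation}
Equivalently, $\sqrt\kappa=\lin^{-1}(\alpha)/\lout^{-1}(\alpha)$. The right-hand side is strictly decreasing in $\alpha$, and equals $1$ at $\alpha=2$. This gives the dependence on $\kappa$ stated in the introduction. In particular, $0<\alpha<2$ and
$$
\gamma:=n-2+\alpha>0.
$$
The radial eigenfunctions are the Kummer and Tricomi functions with parameters $(-\alpha/2,n/2)$, evaluated at $|y|^2/4$; see \cite{T}. Thus \eqref{defalpha} is the same as \eqref{alpha}.

Define
$$
\fa(s)=\begin{cases}a_+&\hbox{if}~s<R,\\ a_-&\hbox{if}~s\ge R,\end{cases}
\qquad\omega(s)=\exp\Big(-\frac12\int_0^s\fa(r)r\,dr\Big),\qquad m(s)=s^{n-1}\omega(s).
$$
We identify functions of $s$ with radial functions of $y\in\Rn$, where $s=|y|$. Rescale the two eigenfunctions in \eqref{defalpha}, and multiply the outer one by a negative constant so that the derivatives match at $s=R$. We obtain $f\in C^{1,1}_{loc}$, with $f(0)=1$, positive in $[0,R)$ and negative in $(R,\infty)$, such that
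\begin{equation}\label{ode}
f''+\frac{n-1}sf'=\frac{\fa}{2}(sf'-\alpha f),\qquad\hbox{that is,}\qquad(mf')'=-\frac\alpha2\fa mf.
\end{equation}
At infinity, $f(s)=-As^\alpha(1+O(s^{-2}))$ with $A>0$, and this expansion can be differentiated. Integrating \eqref{ode} from $0$ or from $\infty$, we see that
\begin{equation}\label{decreasing}
f'(s)<0\quad\hbox{for all}~s>0.
\end{equation}

Let $H^1_\omega$ be the Sobolev space on $\Rn$ with weight $\omega$. The next lemma restates the definition of $\alpha$ and the simplicity of first eigenvalues.

\begin{lem}\label{lem:dirichlet}
If $\psi\in H^1_\omega$ vanishes on $\partial B_R$, then
$$
\int|\nabla\psi|^2\omega\ge\frac\alpha2\int\psi^2\fa\omega.
$$
If equality holds, then $\psi$ is a multiple of $f$ in each component of $\Rn\setminus\partial B_R$. If, in addition, the radial derivative of $\psi$ does not jump across $\partial B_R$, then $\psi\in\R f$.
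\end{lem}

We define $U$ by \eqref{U} for $t<0$. For $t\ge0$, we let $U$ be the solution of $a_-U_t=\Delta U$, given by the heat kernel, with $U(x,0)=-A|x|^\alpha$. Then $U$ is a solution in $\R^{n+1}$, homogeneous of degree $\alpha$, and locally $C^{1,1}$ in all variables away from the origin. It is positive in
$$
D=\{(x,t):t<0,\ |x|<R\sqrt{-t}\},
$$
and negative outside $\overline D$. As a function of $(x,t)$, $\fa$ will denote $a_+$ in $D$ and $a_-$ outside. The function
$$
W(x,t)=-\frac{a_-A\,|x|^{2+\alpha}}{(2+\alpha)(n+\alpha)}+\int_0^tU(x,s)\,ds
$$
is homogeneous of degree $2+\alpha$, and satisfies $W_t=U$ and $\Delta W=c(U)$. By elliptic estimates on time slices, it is continuously differentiable in all variables.

\subsection{The kernel}
For $t<0$, let
$$
\Phi(x,t)=(-t)^{-\gamma/2}\varphi\Big(\frac{|x|}{\sqrt{-t}}\Big),\qquad\varphi(s)=-\int_s^\infty\omega f'\,dr.
$$

\begin{lem}\label{lem:kernel}
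The function $\Phi$ is positive, $\Phi_t$ and $D^2\Phi$ are continuous, and $\Phi_t\ne0$ off $\partial D$. For every $a\in[a_-,a_+]$,
\begin{equation}\label{kernel}
a\Phi_t+\Delta\Phi=-|a-\fa|\,|\Phi_t|.
\end{equation}
Moreover, $\Phi$, $\nabla\Phi$, and $\Phi_t$ have Gaussian decay in $x$, and $\Phi+|z||\nabla\Phi|\le C|z|^{-\gamma}$.
\end{lem}

\begin{proof}
Positivity follows from \eqref{decreasing}. By \eqref{ode}, $\Delta\varphi=-\frac\alpha2\fa\omega f$. This is continuous because $f(R)=0$, so the radial function $\varphi$ is $C^2$. Since $\gamma+2-n=\alpha$,
$$
(\gamma\varphi+s\varphi')'=\alpha\varphi'+s\Delta\varphi=\alpha\omega f'-\frac\alpha2s\fa\omega f=\alpha(\omega f)'.
$$
Both $\gamma\varphi+s\varphi'$ and $\alpha\omega f$ vanish at infinity, so they are equal. Therefore, with $s=|x|/\sqrt{-t}$,
$$
\Phi_t=\frac\alpha2(-t)^{-\gamma/2-1}\omega(s)f(s),\qquad\Delta\Phi=-\fa\Phi_t.
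$$
In $D$ we have $\Phi_t>0$ and $a\le\fa$, and outside $\overline D$ we have $\Phi_t<0$ and $a\ge\fa$. This proves \eqref{kernel}. The bounds follow from homogeneity and the decay of $\omega$.
\end{proof}

\section{Monotonicity formula}\label{sec:monotonicity}

In this section, $c$ only satisfies \eqref{general}, and $a$ and $\mu$ are as in Lemma~\ref{lem:kato}.

\begin{thm}[Monotonicity formula]\label{thm:monotonicity}
Let $u$ be a solution in an open set $\Omega\subset\{t<0\}$. For all $\zeta\in C_c^\infty(\Omega)$,
\begin{equation}\label{identity}
\int\zeta\Phi\,d\mu+\int\zeta\,|a-\fa|\,|u_t|\,|\Phi_t|=\int\zeta_t|\Delta u|\Phi+\int|u_t|\big(2\nabla\zeta\cdot\nabla\Phi+\Phi\Delta\zeta\big).
\end{equation}
If $\Omega=\{t<0\}$ and $u$ has polynomial growth, then
$$
M_u(t):=\int_{\Rn}|\Delta u(x,t)|\,\Phi(x,t)\,dx
$$
agrees a.e.\ with a nonincreasing function. If $M_u$ is constant, then $\mu=0$ and $(a-\fa)u_t=0$ a.e.
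\end{thm}

\begin{proof}
By the definition of $\mu$,
$$
\int\zeta\Phi\,d\mu=\int|u_t|\,(a\partial_t+\Delta)(\zeta\Phi).
$$
Then \eqref{identity} follows from \eqref{kernel} and $a|u_t|=|\Delta u|$.

In the global case, take $\zeta=\chi(t)\zeta_0(x/L)$, where $\chi\ge0$ and $\zeta_0$ is a cutoff function, and let $L\to\infty$. By Lemma~\ref{lem:S}, the $L^2$ norms of $u_t$ on unit cylinders grow at most polynomially, so the last integral in \eqref{identity} tends to zero. We obtain
$$
\int\chi'M_u\,dt=\int\chi\Phi\,d\mu+\int\chi\,|a-\fa|\,|u_t|\,|\Phi_t|\ge0,
$$
which gives both assertions.
\end{proof}

\begin{cor}[Morrey estimate]\label{cor:morrey}
Let $u$ be a solution in $Q_1$ with $|u|\le1$. Then
$$
\int_{Q_r(z_0)}\big(|u_t|+|\Delta u|\big)\le Cr^{n+\alpha}\quad\hbox{for all}~z_0\in Q_{3/4},\ r\le1/16.
$$
\end{cor}

\begin{proof}
Translate so that $z_0=(0,-r^2)$. Let $0\leq\zeta_0\leq1$ equal $1$ in $Q_{1/16}(z_0)$ and vanish near the parabolic boundary of $Q_{1/8}(z_0)$. Let $\chi(t)$ equal $1$ for $t\le-2r^2$, and decrease linearly to $0$ at $t=-r^2$. By approximation, the right-hand side of \eqref{identity} is nonnegative for $\zeta=\chi\zeta_0$. The derivatives of $\zeta_0$ are supported in $\{|z|\ge1/16\}$, where $\Phi$ and $\nabla\Phi$ are bounded. Hence, by Lemma~\ref{lem:S},
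$$
\frac1{r^2}\int_{Q_r(z_0)}|\Delta u|\,\Phi\le C\int_{Q_{1/8}(z_0)}|u_t|\le C.
$$
Finally, $\Phi\ge r^{-\gamma}/C$ in $Q_r(z_0)$, and $\gamma+2=n+\alpha$.
\end{proof}

\section{Optimal regularity of solutions}\label{sec:optimal}

For $\alpha\ne1$, Theorem~\ref{thm1} follows at once from Corollary~\ref{cor:morrey}. For $\alpha=1$, we also need an improvement of flatness. For \eqref{cu}, this was proved in \cite{KSC}, following De Silva \cite{DS}. We give a short proof that covers \eqref{general}. Note that this class of nonlinearities is preserved when we multiply $u$ by a positive constant or add a constant to it.

\begin{lem}[Improvement of flatness]\label{lem:flat}
There is a universal $\delta_1>0$ such that, if $u$ is a solution of \eqref{eq}, \eqref{general} in $Q_1$, $\ell\in\PP_1$, and $\|u-\ell\|_{L^\infty(Q_1)}\le\delta_1|\nabla\ell|$, then
$$
\|u-\ell\|_{\CC^{3/2}(Q_{1/2})}\le C\|u-\ell\|_{L^\infty(Q_1)}.
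$$
\end{lem}

\begin{proof}
\textbf{Step 1.} We claim that there are universal $r_0\le1/4$ and $\bar\delta>0$ such that
\begin{equation}\label{onestep}
\|u-x_n\|_{L^\infty(Q_1)}\le\delta\le\bar\delta\quad\Longrightarrow\quad E_1(u,Q_{r_0})\le r_0^{3/2}\delta.
\end{equation}
Fix $r_0$, to be chosen, and suppose that \eqref{onestep} fails for $u_k$, $c_k$, and $\delta_k\to0$. We may assume that $c_k(0)=0$ and that $c_k\to\bar c$ locally uniformly. The functions $v_k=(u_k-x_n)/\delta_k$ belong to $\cS(Q_1)$, so along a subsequence they converge locally uniformly to some $v\in W^{2,1}_{2,loc}$ with $|v|\le1$. Moreover,
$$
\partial_te_k=\Delta v_k,\qquad e_k=\frac{c_k(x_n+\delta_kv_k)-c_k(x_n)}{\delta_k},
$$
and we may assume that $e_k\to e$ weakly-$*$ in $L^\infty$.

For any constant $\lambda$, we have $(c_k(x_n+\delta_k\lambda)-c_k(x_n))/\delta_k\to\lambda\bar c'(x_n)$ in distributions. Since $c_k$ is increasing, it follows that $\lambda_1\bar c'(x_n)\le e\le\lambda_2\bar c'(x_n)$ on any open set where $\lambda_1<v<\lambda_2$. Hence $e=\bar c'(x_n)v$, and
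$$
\bar c'(x_n)v_t=\Delta v.
$$
The difference quotients of $v$ in time solve the same equation, and are locally bounded in $L^2$. By Lemma~\ref{lem:S}, $|v_t|+|\Delta v|\le C$ in $Q_{1/2}$. Lemma~\ref{lem:campanato} then gives $E_1(v,Q_r)\le Cr^{7/4}$. If $Cr_0^{7/4}\le r_0^{3/2}/2$, this contradicts the choice of $u_k$ for $k$ large.

\medskip

\textbf{Step 2.} After a rotation and a normalization, \eqref{onestep} applies whenever $\|u-\ell\|_{L^\infty(Q_1)}=\delta|\nabla\ell|$ with $\delta\le\bar\delta$. The new approximation $\ell'$ satisfies $|\nabla\ell'-\nabla\ell|\le2\delta|\nabla\ell|/r_0$. If $\bar\delta\le r_0/4$, then $|\nabla\ell'|\ge|\nabla\ell|/2$, so $u(r_0z)/r_0$ satisfies the same hypothesis with a constant at most $2r_0^{1/2}\delta\le\delta$. Iterating at every $z_0\in Q_{1/2}$, starting from $Q_{1/2}(z_0)$, we obtain $E_1(u,Q_r(z_0))\le Cr^{3/2}\|u-\ell\|_{L^\infty(Q_1)}$.
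\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We may assume that $|u|\le1$. Let $z_0\in Q_{1/2}$. By Corollary~\ref{cor:morrey}, we can apply Lemma~\ref{lem:campanato}\,$(b)$ in $Q_{1/8}(z_0)$ with $\beta=\alpha$. If $\alpha<1$, we take $k=0$, and if $\alpha\ge1$, we take $k=1$. We obtain
$$
E_k(u,Q_r(z_0))\le Kr^\alpha\quad\hbox{for all}~r\le1/8,
$$
with $K$ universal. This proves the theorem when $\alpha\ne1$.

For $\alpha=1$, we use a dichotomy similar to that of De Silva and Savin \cite{DSS}. For $j\ge3$, let $r_j=2^{-j}$ and choose $\ell_j\in\PP_1$ with $|u-\ell_j|\le Kr_j$ in $Q_{r_j}(z_0)$. Then $|\nabla\ell_3|\le C$ and $|\nabla\ell_{j+1}-\nabla\ell_j|\le C$. Let $j_0\le\infty$ be the first index with $|\nabla\ell_{j_0}|\ge K/\delta_1$. For all finite $j\le j_0$ we have $|\nabla\ell_j|\le C$, and so $E_0(u,Q_{r_j}(z_0))\le Cr_j$. If $j_0<\infty$, then Lemma~\ref{lem:flat} applies in $Q_{r_{j_0}}(z_0)$, and $u$ has a universal Lipschitz constant in $Q_{r_{j_0}/2}(z_0)$. In either case, $E_0(u,Q_r(z_0))\le Cr$ for all $r\leq1/8$.
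\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
For $n\geq2$, $\alpha$ is strictly decreasing in $\kappa$ and equals $1$ at $\kappa=\kappa_n$. For $n=1$, we always have $\alpha>1$. The result follows from Theorem~\ref{thm1} and $U(x,0)=-A|x|^\alpha$.
\end{proof}

\begin{defn}\label{def:flat}
We say that $u$ is \textit{flat at $z_0$ at scale $r$} if
$$
\|u-\ell\|_{L^\infty(\QQ_r(z_0))}<\delta_2r|\nabla\ell|\quad\hbox{for some}~\ell\in\PP_1.
$$
Here $\delta_2$ is a universal constant, so small that Lemma~\ref{lem:flat} gives the rescaled $\CC^{3/2}$ estimate and the bound $|\nabla u-\nabla\ell|\le|\nabla\ell|/2$ in $\QQ_{r/2}(z_0)$.
\end{defn}

In particular, a free boundary point at which $u$ is flat at some scale is regular.

\section{The linearized problem}\label{sec:linear}

Linearizing \eqref{bellman} at $W$ gives
\begin{equation}\label{lin}
\fa v_t=\Delta v.
\end{equation}
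Let $\cK$ be the span of $W$, $W_t$, $\partial_1W,\dots,\partial_nW$, and the harmonic polynomials in $x$ of degree at most $2+\alpha$. These functions belong to $W^{2,1}_{2,loc}(\R^{n+1})$ and solve \eqref{lin}. They are generated by the symmetries of \eqref{bellman}, and we show that they account for all the slow modes.

\begin{thm}\label{thm:linear}
There is a universal $\beta_1>2+\alpha$ with the following property. If $v\in W^{2,1}_{2,loc}(\QQ_1)$ solves \eqref{lin} and $|v|\le1$, then there is $p\in\cK$, with universally bounded coefficients, such that
$$
\|v-p\|_{L^\infty(\QQ_r)}\le Cr^{\beta_1}\quad\hbox{for all}~r\le1.
$$
\end{thm}

In the variables $V(y,\tau)=v(e^{-\tau/2}y,-e^{-\tau})$, equation \eqref{lin} becomes
$$
V_\tau=\cL V,\qquad\cL=\frac1{\fa\omega}\dive(\omega\nabla\,\cdot\,).
$$
The operator $\cL$ is self-adjoint in $H=L^2(\fa\omega\,dy)$, with form domain $H^1_\omega$. It has compact resolvent, since $\omega$ is comparable to a Gaussian. We say that an eigenfunction has \textit{degree} $\beta$ if $\cL\psi=-\frac\beta2\psi$. It corresponds to a solution of \eqref{lin} in $\{t<0\}$ which is homogeneous of degree $\beta$.

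By rotation invariance, $H$ has a basis of eigenfunctions that are products of a radial function and a spherical harmonic. (For $n=1$, the harmonics are $1$ and $\sgn y$, of orders $0$ and $1$.) These eigenfunctions are $C^{1,1}_{loc}$, and smooth up to $\partial B_R$ from each side. Outside $B_R$ they are given by Tricomi functions, so they have polynomial growth together with their derivatives.

The proof of Theorem~\ref{thm:linear} requires two lemmas. Let $J=\frac R2(a_+-a_-)$, and write $[\psi]=\psi(R+)-\psi(R-)$.

\begin{lem}\label{lem:g}
The function $g(s)=-2nf'(s)/s-\alpha c(f(s))$ is continuous and positive for $s>0$, and
$$
(mg')'=\Big(\frac{2n}{s^2}-\frac\alpha2\fa\Big)mg\quad\hbox{for}~s\ne R,\qquad[g']=-\frac{n+\alpha}nJg(R).
$$
\end{lem}

\begin{proof}
For $s\ge R$, positivity follows from $f\le0$ and $f'<0$. For $s<R$, we integrate \eqref{ode} and use that $\omega f$ is decreasing in $[0,R]$:
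$$
-mf'=\frac{\alpha a_+}2\int_0^sr^{n-1}\omega f\,dr>\frac{\alpha a_+}{2n}\,s\,mf.
$$
This says that $g>0$.

On either side of $R$, let
$$
N\psi=\psi''+\Big(\frac{n-1}s-\frac{\fa s}2\Big)\psi'+\Big(\frac{\alpha\fa}2-\frac{2n}{s^2}\Big)\psi.
$$
By \eqref{ode}, $Nf=-2nf/s^2$. The function $\phi=f'/s$ satisfies $s\phi'+n\phi=\frac\fa2(s^2\phi-\alpha f)$. Differentiating this identity gives
$$
\phi''+\Big(\frac{n+1}s-\frac{\fa s}2\Big)\phi'=\frac{\fa(2-\alpha)}2\phi.
$$
Hence $N\phi=\fa\phi-2(s\phi'+n\phi)/s^2=\alpha\fa f/s^2$, and $Ng=-N(2n\phi+\alpha\fa f)=0$.

Finally, \eqref{ode} gives $[\phi']=-J\phi(R)$, and $[c(f)']=-2J\phi(R)$. Since $g(R)=-2n\phi(R)$, the jump condition follows.
\end{proof}

\begin{lem}[Nondegeneracy]\label{lem:spectrum}
The eigenfunctions of $\cL$ of degree at most $2+\alpha$ span the space $\{p(\cdot,-1):p\in\cK\}$.
\end{lem}

\begin{proof}
\textbf{Step 1.} Fix a normalized spherical harmonic $Y$ of order $k$. Let $X$ be the span of the eigenfunctions with angular part $Y$ and degree at most $2+\alpha$. Define $T\psi=\Delta\psi/\fa$ for $\psi\in X$. The kernel of $T$ is contained in $\R|y|^kY$.

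If $\psi$ has degree $\beta$, then $d=T\psi=\frac12(y\cdot\nabla\psi-\beta\psi)$ is locally Lipschitz and belongs to $H^1_\omega$. Applying $\Delta$, we obtain
$$
\Delta d=\frac12y\cdot\nabla(\fa d)-\frac{\beta-2}2\fa d
$$
in distributions. The singular part of the right-hand side is $-Jd$ times the surface measure on $\partial B_R$. Therefore, the radial derivative of $d$ jumps by $-Jd$ across $\partial B_R$, and for all $\xi\in H^1_\omega$,
$$
q(d,\xi):=\int\Big(\nabla d\cdot\nabla\xi-\frac\alpha2\fa d\,\xi\Big)\omega-J\int_{\partial B_R}d\,\xi\,\omega=\frac{\beta-2-\alpha}2\langle d,\xi\rangle_H.
$$
As $q$ is symmetric, the images of eigenfunctions of different degrees are orthogonal. It follows that
\begin{equation}\label{qneg}
q(d,d)\le0\quad\hbox{for all}~d\in T(X).
\end{equation}
If $d\in T(X)$ vanishes on $\partial B_R$, then its radial derivative does not jump, and \eqref{qneg} forces equality in Lemma~\ref{lem:dirichlet}. Thus
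\begin{equation}\label{trace}
d\in T(X),\quad d=0~\hbox{on}~\partial B_R\quad\Longrightarrow\quad d\in\R f.
\end{equation}

\medskip

\textbf{Step 2.} The traces on $\partial B_R$ of the elements of $T(X)$ are multiples of $Y$. If $k=0$, then \eqref{trace} gives $\dim T(X)\le2$, so $\dim X\le3$. Hence $X$ is spanned by the values at $t=-1$ of $1$, $W_t$, and $W$, which have the distinct degrees $0$, $\alpha$, and $2+\alpha$.

If $k=1$, say $Y$ is a multiple of $y_i/|y|$, then \eqref{trace} gives $\dim X\le2$. Hence $X$ is spanned by $y_i$ and $\partial_iW(\cdot,-1)$, which have degrees $1$ and $1+\alpha$.

\medskip

\textbf{Step 3.} Let $k\ge2$, so that $k(k+n-2)\ge2n$. Let $d=b(s)Y\in T(X)$. For $s\ne R$, we have the identity
$$
m(b')^2+\frac{(mg')'}gb^2=mg^2\Big(\Big(\frac bg\Big)'\Big)^2+\Big(\frac{mb^2g'}g\Big)'.
$$
We integrate over $(0,R)$ and $(R,\infty)$. There is no boundary term at $0$, where $b=O(s^2)$ and $g'/g=O(1/s)$ because $g$ is analytic. There is none at infinity, where $g'/g$ is bounded. By Lemma~\ref{lem:g},
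$$
q(d,d)\ge\Big(\frac{n+\alpha}n-1\Big)Jm(R)b(R)^2=\frac\alpha nJm(R)b(R)^2.
$$
By \eqref{qneg}, $b(R)=0$, and then $d=0$ by \eqref{trace}. So $X\subset\R|y|^kY$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $\Pi$ be the orthogonal projection in $H$ onto the space in Lemma~\ref{lem:spectrum}, and let $\beta_1>2+\alpha$ be the next degree in the spectrum. Take $\zeta\in C_c^\infty(B_{3/4})$ with $\zeta=1$ in $B_{1/2}$. For $\tau\ge1$, the function $V(y,\tau)=(\zeta v)(e^{-\tau/2}y,-e^{-\tau})$ satisfies
$$
V_\tau=\cL V+G,\qquad G=-\frac{e^{-\tau}}{\fa}\,(2\nabla\zeta\cdot\nabla v+v\Delta\zeta)(e^{-\tau/2}y,-e^{-\tau}).
$$
The function $G$ is supported in $\{|y|\ge e^{\tau/2}/2\}$, where $\omega\le C\exp(-e^\tau/C)$. By Lemma~\ref{lem:S}, it follows that $\int_1^\infty e^{\beta_1\tau/2}\|G\|_H\,d\tau\le C$. Define
$$
P(\tau)=e^{(\tau-1)\cL}\Pi V(1)+\int_1^\infty e^{(\tau-s)\cL}\Pi G(s)\,ds.
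$$
Then $P$ corresponds to some $p\in\cK$ with bounded coefficients, and Duhamel's formula gives
$$
\|V(\tau)-P(\tau)\|_H\le Ce^{-\beta_1\tau/2}.
$$

Fix $L\ge2$ and let $r\le1/(8L)$. By the last estimate, the $L^2$ average of $v-p$ over $B_{2Lr}\times(-2r^2,-r^2]$ is at most $C(L)r^{\beta_1}$. Since $v-p\in\cS(\QQ_1)$, Lemma~\ref{lem:S} gives $|v-p|\le C(L)r^{\beta_1}$ on $B_{Lr}\times\{-r^2\}$. By Lemma~\ref{lem:barrier},
$$
\|v-p\|_{L^\infty(\QQ_r)}\le C(L)r^{\beta_1}+Ce^{-L/\sqrt n}\|v-p\|_{L^\infty(\QQ_{Lr})}.
$$
We choose $L$ so that $Ce^{-L/\sqrt n}\le L^{-\beta_1}/2$, and iterate.
\end{proof}

\section{Stability of the extremal singularity}\label{sec:stability}

We call $w$ a \textit{potential} if $w$ and $w_t$ are continuous and $\Delta w=c(w_t)$ in distributions. In this case, $w_t$ solves \eqref{eq}. The class of potentials is invariant under translations, dilations, multiplication by positive constants, and addition of harmonic functions of $x$. The difference of two potentials belongs to $\cS$. For this reason, we carry out the iteration on $w$ and not on $u$. Let $\eta_0=(\beta_1-2-\alpha)/2$.

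\begin{lem}\label{lem:improve}
There are universal $r_0\in(0,1/8)$, $\bar\delta>0$, and $C$ with the following property. If $w$ is a potential in $\QQ_1$ with $\|w-W\|_{L^\infty(\QQ_1)}\le\delta\le\bar\delta$, then there are $\lambda$, $z_1=(x_1,t_1)$, and a harmonic polynomial $h(x)$ such that $|\lambda-1|+|x_1|+|t_1|\le C\delta$ and
$$
\|\lambda^{-1}w(z_1+\cdot)-h-W\|_{L^\infty(\QQ_{r_0})}\le r_0^{2+\alpha+\eta_0}\delta.
$$
\end{lem}

\begin{proof}
Fix $r_0$ and $C$, to be chosen, and suppose that the lemma fails for $w_k$ and $\delta_k\to0$. The functions $v_k=(w_k-W)/\delta_k$ satisfy $|v_k|\le1$ and
$$
a_k\partial_tv_k=\Delta v_k,\qquad a_k=\frac{c(\partial_tw_k)-c(U)}{\partial_tw_k-U},
$$
where we set $a_k=\fa$ if the denominator vanishes. By Lemma~\ref{lem:S}, along a subsequence, $v_k\to v$ locally uniformly and weakly in $W^{2,1}_{2,loc}$, and $\partial_tw_k-U=\delta_k\partial_tv_k\to0$ a.e. Since $U\ne0$ a.e., we have $a_k\to\fa$ a.e., and $v$ solves \eqref{lin}.

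Let $p=bW-\xi\cdot\nabla W-\xi_0W_t+h$ be given by Theorem~\ref{thm:linear}. Set $\lambda_k=1+b\delta_k$ and $z_k=(\delta_k\xi,\delta_k\xi_0)$. Since $W$ is continuously differentiable,
$$
w_k=\lambda_kW(\cdot-z_k)+\delta_kh+\delta_k\big(v-p+o(1)\big)\quad\hbox{uniformly in}~\QQ_{2r_0}.
$$
There, $|v-p|\le C_1r_0^{2+\alpha+2\eta_0}$ with $C_1$ universal. If $C_1r_0^{\eta_0}\le1/2$ and $C$ bounds $|b|+|\xi|+|\xi_0|$, the conclusion holds for $w_k$ when $k$ is large. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
\textbf{Step 1.} Let $e(x)$ be the Newtonian potential with $\Delta e=(c(u)-c(U))(\cdot,0)\chi_{B_1}$. Then
$$
w_0=W+e(x)+\int_0^t(u-U)\,ds
$$
is a potential in $\QQ_1$, with $\partial_tw_0=u$ and $|w_0-W|\le C\delta$. Applying Lemma~\ref{lem:improve} repeatedly, we obtain potentials
$$
w_{j+1}(z)=r_0^{-2-\alpha}\big(\lambda_j^{-1}w_j(z_j+r_0z)-h_j(r_0x)\big),
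$$
with $\|w_j-W\|_{L^\infty(\QQ_1)}\le\varepsilon_j:=C\delta r_0^{j\eta_0}$. Their time derivatives are
$$
u_j(z)=\theta_j^{-1}r_0^{-j\alpha}u(Z_j+r_0^jz),
$$
where $\theta_0=1$, $Z_0=0$, $\theta_{j+1}=\theta_j\lambda_j$, and $Z_{j+1}=Z_j+r_0^jz_j$. Hence $\theta_j\to\theta$ and $Z_j\to z_*$, with $|x_*|+|t_*|\le C\delta$ and
$$
|\theta-\theta_j|\le C\varepsilon_j,\qquad|z_*-Z_j|\le C\varepsilon_j^{1/2}r_0^j.
$$

By Lemma~\ref{lem:S} applied to $w_j-W$, we have $\|u_j-U\|_{L^2(\QQ_{3/4})}\le C\varepsilon_j$. The same lemma, applied to $u_j$, bounds $u_j$ in $\CC^\sigma(\QQ_{1/2})$. By interpolation, $|u_j-U|\le C\varepsilon_j^\nu$ in $\QQ_{1/2}$, for a universal $\nu>0$. Using the H\"older continuity of $U$ and decreasing $\nu$, we get
$$
|r_0^{-j\alpha}u(z_*+r_0^jz)-\theta U(z)|\le C\varepsilon_j^\nu\quad\hbox{for all}~z\in\QQ_{1/4},\ j\ge0.
$$
This proves \eqref{expansion} for every $\eta\le\nu\eta_0$. In particular, $u(\cdot,t_*)$ has a local maximum, equal to zero, at $x_*$, so $z_*$ is singular.

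\medskip

\textbf{Step 2.} We claim that there is a universal $c_0>0$ such that
\begin{equation}\label{flatnear}
u~\hbox{is flat at scale}~c_0|z_1-z_*|~\hbox{at every}~z_1\in F(u)\cap\QQ_{1/8}(z_*)\setminus\{z_*\}.
\end{equation}
Translate so that $z_*=0$. Let $\rho=|z_1|$, $\hat z=\rho^{-1}z_1$, and $\hat u(z)=\theta^{-1}\rho^{-\alpha}u(\rho z)$. By \eqref{expansion}, $|\hat u-U|\le C\delta^\nu$ in $\QQ_{1/8}(\hat z)$, so $|U(\hat z)|\le C\delta^\nu$. If $\delta_0$ is small, then $\hat z=(\hat x,\hat t)$ is close to $\partial D\cap\{|z|=1\}$. Thus $\hat t<0$ and, by \eqref{decreasing}, $\nabla U(\hat z)$ is a negative multiple of $\hat x$ of length at least $1/C$. With $\ell(x)=\nabla U(\hat z)\cdot(x-\hat x)$, we have
$$
|\hat u-\ell|\le C(c_0^2+\delta^\nu)\quad\hbox{in}~\QQ_{c_0}(\hat z).
$$
Choosing first $c_0$ and then $\delta_0$ small gives \eqref{flatnear}.

It follows that $z_1$ is regular, $t_1<0$, and $x_1\cdot\nabla u(z_1)<0$. So, at each fixed time, a ray from the origin meets $F(u)\cap\QQ_{1/8}$ at most once. For small $t<0$, \eqref{expansion} gives $u(0,t)>0$ and $u(x,t)<0$ for $|x|=2R\sqrt{-t}$, so it meets it exactly once. At this point, $|f(|x|/\sqrt{-t})|\le C|t|^{\eta/2}$. Since $f'(R)\ne0$, the stated expansion of the radius follows.
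\end{proof}

\section{Classification of singular points}\label{sec:classification}

We begin with the equality case of the monotonicity formula.

\begin{prop}[Rigidity]\label{prop:rigidity}
Let $u$ be a solution in $\R^{n+1}$ with $|u(z)|\le K(1+|z|)^\alpha$. Then either $u\in\PP_1$, or there are $\theta>0$ and $L_k\to\infty$ such that $L_k^{-\alpha}u(L_kz)\to\theta U(z)$ locally uniformly.
\end{prop}

\begin{proof}
If $u_t=0$ a.e.\ in $\{t<0\}$, then $u$ is a harmonic function of $x$ there, with subquadratic growth. By Lemma~\ref{lem:barrier}, $u\in\PP_1$. Assume now that this is not the case, so that $\Theta=\lim_{t\to-\infty}M_u(t)>0$.

\medskip

\textbf{Step 1.} The rescalings $u_L(z)=L^{-\alpha}u(Lz)$ satisfy $|u_L|\le K(L^{-1}+|z|)^\alpha$ and, since $\gamma=n-2+\alpha$,
$$
M_{u_L}(t)=M_u(L^2t).
$$
By Lemma~\ref{lem:S}, $\int_{-2}^{-1}M_{u_L}\,dt$ is bounded for $L\ge1$, so $\Theta<\infty$. Along a sequence $L_k\to\infty$, the functions $u_k=u_{L_k}$ converge to a solution $v$ with $|v|\le K|z|^\alpha$. The convergence is locally uniform and weak in $W^{2,1}_{2,loc}$, and by interpolation $\nabla u_k\to\nabla v$ in $L^2_{loc}$.

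Let $a_k$ and $a$ be the coefficients of $u_k$ and $v$. For every test function $\zeta$,
$$
\int\zeta a_k(\partial_tu_k)^2=\int\zeta\,\partial_tu_k\,\Delta u_k=\int\Big(\frac12\zeta_t|\nabla u_k|^2-\partial_tu_k\nabla u_k\cdot\nabla\zeta\Big)\longrightarrow\int\zeta av_t^2.
$$
On $\{v\ne0\}$, we have $a_k\to a$ and $\partial_tu_k\to v_t$ pointwise, by interior estimates for the heat equation. On $\{v=0\}$, we have $v_t=0$ a.e. Together with the convergence of the norms, this gives $\sqrt{a_k}\,\partial_tu_k\to\sqrt a\,v_t$ in $L^2_{loc}$, and therefore $\Delta u_k\to\Delta v$ in $L^2_{loc}$. Using the uniform growth bound and the decay of $\Phi$, we conclude that $M_v\equiv\Theta$.

\medskip

\textbf{Step 2.} By Theorem~\ref{thm:monotonicity}, in $\{t<0\}$ the function $d=|v_t|$ satisfies
$$
(a-\fa)d=0\quad\hbox{a.e.},\qquad\partial_t(\fa d)=\Delta d.
$$
In particular, $d$ is a nonnegative solution of a heat equation in each component of $\{t<0\}\setminus\partial D$. We claim that it is positive there.

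Suppose that $d$ vanishes at a point $(x_1,t_1)$ of a component $\Omega$. By the strong maximum principle, $d=0$ in $\Omega\cap\{t<t_1\}$. We may then replace $\fa$ on this set by its other value without changing $\fa d$. Thus, for $t<t_1$, $d$ solves a heat equation with constant coefficients across $\partial\Omega$, and so it also vanishes in the adjacent components. Repeating this if $n=1$, we get $d=0$ for all $t<t_1$. This contradicts $M_v\equiv\Theta>0$.

\medskip

\textbf{Step 3.} It follows that $a=\fa$ a.e.\ in $\{t<0\}$. Hence $v$ solves \eqref{lin} there, $v\ge0$ in $D$, and $v\le0$ outside $D$. In self-similar variables,
$$
V_\tau=\cL V,\qquad\|V(\tau)\|_H\le CKe^{-\alpha\tau/2}\quad\hbox{for all}~\tau\in\R.
$$
The component of $V$ along an eigenfunction of degree $\beta$ is a multiple of $e^{-\beta\tau/2}$, so it vanishes unless $\beta=\alpha$. Therefore $V=e^{-\alpha\tau/2}\psi$, where $\psi$ is an eigenfunction of degree $\alpha$ which vanishes on $\partial B_R$. By Lemma~\ref{lem:dirichlet}, $\psi=\theta f$, and $\theta>0$ because $v\geq0$ in $D$ and $\Theta>0$. By Lemma~\ref{lem:barrier}, $v=\theta U$ in $\R^{n+1}$.
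\end{proof}

Theorem~\ref{thm2} is a consequence of the next result, which describes all free boundary points.

\begin{prop}\label{prop:structure}
There are universal $\eta\in(0,1)$ and $C$ with the following property. Let $u$ be a solution in $\QQ_1$ with $|u|\le1$ and $u(0)=0$. Then there are $d\in[0,1]$, $\theta\in[0,C]$, and $z_*$ with $|z_*|\le Cd$, such that
$$
\|u-\theta U(\cdot-z_*)\|_{L^\infty(\QQ_r)}\le Cr^{\alpha+\eta}\quad\hbox{for all}~d<r\le1.
$$
If $d>0$, then $u$ is flat at the origin at scale $d$.
\end{prop}

\begin{proof}
Let $S(r)=\sup_{\QQ_r}|u|$. We call a scale $r$ \textit{good} if either $u$ is flat at the origin at scale $r$, or
\begin{equation}\label{round}
\|u(r\,\cdot)-\theta_1U\|_{L^\infty(\QQ_1)}<\delta_0\theta_1\quad\hbox{for some}~\theta_1>0.
\end{equation}
Both conditions are open under uniform convergence, and invariant under multiplication of $u$ by positive constants.

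\medskip

\textbf{Step 1.} We claim that there are universal $\eta$ and $C$ such that
\begin{equation}\label{gap}
\hbox{if no scale in}~(r,1]~\hbox{is good, then}~S(r)\le Cr^{\alpha+\eta}.
\end{equation}
Otherwise, there are solutions $u_k$ and radii $\rho_k$ such that no scale in $(\rho_k,1]$ is good for $u_k$, and $S_k(\rho_k)>k\rho_k^{\alpha+1/k}$. Let $r_k\ge\rho_k$ be the largest radius with $S_k(r_k)\ge kr_k^{\alpha+1/k}$. Then $r_k\to0$, and $v_k(z)=u_k(r_kz)/S_k(r_k)$ satisfies
$$
v_k(0)=0,\qquad\sup_{\QQ_1}|v_k|=1,\qquad\sup_{\QQ_L}|v_k|\le L^{\alpha+1/k}\quad\hbox{for}~1\le L\le1/r_k.
$$
A subsequence converges locally uniformly to a nonconstant solution $v$ in $\R^{n+1}$, to which Proposition~\ref{prop:rigidity} applies. In both of its alternatives, $v$ has a good scale $L>1$. Then $Lr_k\in(\rho_k,1]$ is good for $u_k$ when $k$ is large, a contradiction.

We decrease $\eta$, if necessary, so that Theorem~\ref{thm3} holds with the same exponent.

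\medskip

\textbf{Step 2.} If no scale in $(0,1]$ is good, we take $d=0$, $\theta=0$, and $z_*=0$. Otherwise, choose a good scale $r_1\le1$ such that no scale in $(2r_1,1]$ is good. By \eqref{gap},
\begin{equation}\label{above}
S(r)\le Cr^{\alpha+\eta}\quad\hbox{for}~r_1\le r\le1.
\end{equation}
If $u$ is flat at scale $r_1$, we take $d=r_1$, $\theta=0$, and $z_*=0$.

It remains to consider the case where \eqref{round} holds at $r=r_1$. We may assume that $\delta_0$ is small. Then $\theta_1\le Cr_1^{\alpha+\eta}$ by \eqref{above}. Theorem~\ref{thm3}, applied to $u(r_1\cdot)/\theta_1$, gives $z_*$ with $|z_*|\le r_1/16$ and $0<\theta\le Cr_1^\eta$ such that
$$
|u(z)-\theta U(z-z_*)|\le C|z-z_*|^{\alpha+\eta}
$$
in $\QQ_{r_1/4}(z_*)$. In the rest of $\QQ_1$ we have $|z-z_*|\ge r_1/4$, so the same inequality follows from \eqref{above} and the bound for $\theta$. We take $d=c_0|z_*|$. If $d>0$, then $u$ is flat at the origin at scale $d$, by \eqref{flatnear}.
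\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Apply Proposition~\ref{prop:structure} to $u(z_0+\frac12z)$. Since $z_0$ is singular, $u$ is not flat at $z_0$ at any scale. Hence $d=0$ and $z_*=0$, which gives the expansion. If $\theta>0$, then $\theta^{-1}r^{-\alpha}u(z_0+rz)\to U$ uniformly in $\QQ_1$ as $r\to0$. By Theorem~\ref{thm3}, a neighborhood of $z_0$ contains only one singular point.
\end{proof}

\section{Optimal regularity for the Bellman equation}\label{sec:bellman}

For a potential $w$, let $A_w(z_0,r)=r^{-3}E_2(w,\QQ_r(z_0))$. A uniform bound for $A_w$ is equivalent to a $C^{2,1}$ estimate.

\begin{lem}\label{lem:compare}
Let $w$ and $\bar w$ be bounded potentials in $\QQ_r(z_0)$, and let $0\le d<r$ and $\varepsilon\in(0,1)$. Suppose that
$$
A_{\bar w}(z_0,\rho)\le K\quad\hbox{and}\quad\|w_t-\bar w_t\|_{L^\infty(\QQ_\rho(z_0))}\le K\rho\,(\rho/r)^\varepsilon\quad\hbox{for}~d<\rho\le r.
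$$
Then $A_w(z_0,\rho)\le C(\varepsilon)(A_w(z_0,r)+K)$ for $d<\rho\le r$.
\end{lem}

\begin{proof}
By scaling, we may assume that $r=1$ and $z_0=0$. Since $|(\partial_t-\Delta)(w-\bar w)|\le C|w_t-\bar w_t|$, the result follows from the second estimate of Lemma~\ref{lem:campanato}, with $k=3$ and $\beta=3+\varepsilon$.
\end{proof}

Every $\ell\in\PP_1$ is the time derivative of a potential $w_\ell=t\ell(x)+\Psi(x)$, where $\Psi$ depends on one variable and $\Delta\Psi=c(\ell)$. It satisfies $A_{w_\ell}\le C|\nabla\ell|$ at all points and scales.

\begin{proof}[Proof of Theorem~\ref{thm4}]
We may assume that $|w|\le1$. Let $u=w_t$. By Lemma~\ref{lem:S}, applied first to $w$ and then to $u$, the function $u$ is locally bounded by a universal constant. By Theorem~\ref{thm1}, $\|u\|_{\CC^\alpha(\QQ_{7/8})}\le C$.

If $\alpha<1$, then $w_t-\Delta w=u-c(u)\in\CC^\alpha$, and the Schauder estimates give the result. If $\alpha>1$, we apply Lemma~\ref{lem:compare} with $d=0$ and $\bar w=w_\ell$, where $\ell$ is the Taylor polynomial of $u$ at $z_0$.

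Let $\alpha=1$. The previous argument shows that $W$ is locally $C^{2,1}$ away from the origin. Since $W$ is homogeneous of degree $3$, $A_W$ is bounded at all points and scales.

Suppose first that $z_0\in F(u)\cap\QQ_{3/4}$, and let $d$, $\theta$, $z_*$ be given by Proposition~\ref{prop:structure}, rescaled to $\QQ_{1/16}(z_0)$. Lemma~\ref{lem:compare}, with $\bar w=\theta W(\cdot-z_*)$, gives $A_w(z_0,\rho)\le C$ for $d\le\rho\le1/16$, $\rho>0$. If $d>0$, then $u$ is flat at $z_0$ at scale $d$, and $|u|\le Cd$ in $\QQ_d(z_0)$ because $u$ is Lipschitz. By Lemma~\ref{lem:flat}, the Taylor polynomial $\ell$ of $u$ at $z_0$ satisfies $|\nabla\ell|\le C$ and
$$
\|u-\ell\|_{L^\infty(\QQ_\rho(z_0))}\le C\rho\,(\rho/d)^{1/2}\quad\hbox{for}~\rho\le d.
$$
A second application of Lemma~\ref{lem:compare}, with $\bar w=w_\ell$, gives $A_w(z_0,\rho)\le C$ for all $\rho\le d$.

Now let $z_0\in\QQ_{1/2}\setminus F(u)$, and let $r\le1/64$ be the largest radius such that $\QQ_r(z_0)$ does not meet $F(u)$. For $r\le\rho\le1/64$, we have $A_w(z_0,\rho)\le C$. This is trivial if $r=1/64$, and otherwise it follows from the bound at a nearby free boundary point. In $\QQ_r(z_0)$, $w$ solves a heat equation, so interior estimates give $A_w(z_0,\rho)\le CA_w(z_0,r)$ for $\rho\le r$. This completes the estimate.

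Finally, $W$ shows that the exponent for $w_t$ is optimal, and that the exponent for $w$ is optimal when $\alpha<1$. When $\alpha\ge1$, the solution $tx_n+\frac16x_n^2\,c(x_n)$ has a discontinuous third derivative.
\end{proof}

\end{document}
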